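# Hilbert's fourteenth problem holds exactly for the groups whose unipotent radical has dimension at most one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a linear algebraic group over an arbitrary field. We prove that if the geometric unipotent radical of $G$ has dimension at least two, then $G$ has a finite-dimensional linear representation whose ring of invariants is not finitely generated. Together with the known positive results, this determines, in every characteristic, the groups for which Hilbert's fourteenth problem has an affirmative answer.

## 1. Introduction

A *linear algebraic group* over a field $k$ is a smooth affine $k$-group of finite type, not necessarily connected. A *representation* is a finite-dimensional rational representation over $k$. We write $u(G)$ for the dimension of the unipotent radical of $G_{\bar k}$.

Hilbert's fourteenth problem, in its invariant-theoretic form, asks whether $k[V]^G$ is finitely generated for a representation $V$ of $G$. Nagata showed that the answer can be negative. This leaves the question:

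> For which groups $G$ is $k[V]^G$ finitely generated for every representation $V$?

### Previously known results

Finite generation holds when $u(G)=0$, by the work of Hilbert, Weyl, Nagata [N2] and Haboush [Hab]. It holds for $\mathbb G_a$ in characteristic zero by Weitzenböck's theorem [W, S], and in every characteristic by a recent theorem of Bunnett [B]. Hence it holds whenever $u(G)\le1$.

Counterexamples were known for particular groups, including:

- $\mathbb G_a^{13}$ (Nagata [N1]);
- $\mathbb G_a^3$ over $\mathbb C$ (Mukai [M]) and over every field (Totaro [To]);
- $\mathbb G_a^4\rtimes\mathbb G_a$ in characteristic zero (Freudenburg [F]);
- $\mathbb G_a^2$ over $\mathbb C$ (Tevelev [Te], December 2026, answering a question of Mukai).

A counterexample for a quotient of $G$ is also one for $G$. So Tevelev's example covers all complex unipotent groups of dimension at least two. This argument does not reach a group such as $\mathrm{SL}_n\ltimes\mathbb G_a^n$, which has no nontrivial solvable quotient. Nor does it reach two-dimensional unipotent groups in characteristic $p$, some of which do not even have $\mathbb G_a^2$ as a quotient.

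For actions on arbitrary affine varieties the corresponding question was answered by Popov [P]: only reductive groups always have finitely generated invariants. The case of $\mathbb G_a$ shows that the answer for linear representations is different.

### New results

**Theorem A.** *Let $G$ be a linear algebraic group over any field $k$. Then $k[V]^G$ is finitely generated for every representation $V$ of $G$ if and only if $u(G)\le1$.*

The new assertion is the "only if" direction. It gives counterexamples, over every field, for:

- every unipotent group of dimension at least two, including $\mathbb G_a^2$ and the Witt vectors of length two in characteristic $p$;
- every semidirect product $R\ltimes W$, with $R$ reductive and $W$ a representation of dimension at least two, such as the affine, Euclidean and Poincaré groups;
- every parabolic subgroup $P$ of a connected reductive group $H$ with $\dim H/P\ge2$.

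No Levi decomposition is assumed.

All these counterexamples come from one construction. A *pointed vector space* is a pair $(E,e)$ with $E$ finite-dimensional and $0\ne e\in E$. Put
$$
Q(E,e)=\{F\in \operatorname{Sym}^4(E^*) : F(e)=0\},\qquad V_r(E,e)=E^{\oplus r}\oplus Q(E,e).
$$
An isomorphism of pointed spaces induces an isomorphism of these spaces. In particular, the stabiliser of $e$ in $\mathrm{GL}(E)$ acts on $V_r(E,e)$.

Let $E_n=k^{n+1}$, with basis $e_0,\dots,e_n$. For $\lambda\in k^n$ define $\tau(\lambda)\in\mathrm{GL}(E_n)$ by
$$
\tau(\lambda)e_0=e_0,\qquad \tau(\lambda)e_i=e_i+\lambda_ie_0\quad(1\le i\le n).
$$
These matrices form an algebraic subgroup $T_n\cong\mathbb G_a^n$.

**Theorem B.** *For every field $k$ and every $n\ge2$, the algebra $k[V_{n+1}(E_n,e_0)]^{T_n}$ is not finitely generated.*

For $n=2$ this is a $23$-dimensional representation of $\mathbb G_a^2$, consisting of three vectors in $k^3$ and a ternary quartic vanishing at $e_0$. It is defined over $\mathbb Z$ and is a counterexample over every field, including $\mathbb F_2$. The feature that matters for Theorem A is that the action of $T_n$ extends to the whole affine group $\mathrm{GL}_n\ltimes T_n$.

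### Method and credits

Chen and Ikoma [CI] proved that every ring occurring in Hilbert's problem is contained in a finitely generated subalgebra of its own fraction field. Theorem A says for which groups this subfiniteness can always be improved to finiteness. We do not invoke their theorem, but two of their arguments resemble steps of ours.

The first is their way of removing an auxiliary parameter: keep the finitely many coefficients that occur, and specialise at a point where no denominator vanishes [CI, Lemmas 2.4 and 2.5]. Similarly, in Lemma 4.1 and §5.3, equivariant data depending on a parameter are absorbed into a finite-dimensional representation, from which the original data can be recovered as a direct summand.

The second is that, for a graded linear series, finite generation forces a linear bound on slopes [CI, Lemma 4.3]. We violate such a bound in §3.

Non-torsion line bundles on elliptic curves are a classical source of infinite generation, going back to Rees [Re]. Lemma 4.1 is in the spirit of results of Cline, Donkin and Parshall–Scott on stable modules; see [PS]. The use of $\mathrm{SL}_2$ to study $\mathbb G_a$-actions follows Seshadri [S] and Bunnett [B].

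## 2. Standard facts

"Reductive" does not imply connected. In (F3)–(F6) the field is algebraically closed.

**(F1)** Taking invariants commutes with flat base change over a ring of invariants. In particular it commutes with field extension, with inverting an invariant, and with tensoring by an algebra with trivial action. A $k$-algebra is finitely generated if and only if it is so after a field extension.

**(F2)** If $V$ is a direct summand of a representation $V'$ of $G$, then restriction $k[V']^G\to k[V]^G$ is surjective.

**(F3)** If a reductive group acts rationally on a finitely generated algebra, the invariants are finitely generated [N2, Hab].

**(F4)** If $R\subset\mathrm{GL}_N$ is a closed reductive subgroup, the coset variety $R\backslash\mathrm{GL}_N$ is affine [Ri].

**(F5)** If $N$ is a smooth connected unipotent normal subgroup of a linear algebraic group $G$, then $G\to G/N$ has a section as a morphism of varieties. Indeed, $N$ is an iterated extension of copies of $\mathbb G_a$, and $\mathbb G_a$-torsors over affine varieties are trivial.

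**(F6)** A line bundle on a proper scheme is ample if its pullback under a finite surjective morphism is ample. For a proper morphism of varieties, a line bundle that is ample on one fibre is relatively ample over a neighbourhood of the corresponding point; flatness is not required [EGA, 2.6.2 and 4.7.1]. A direct sum of ample line bundles is an ample vector bundle [Har].

## 3. Proof of Theorem B

By (F1) we may assume that $k$ is algebraically closed and uncountable. Write
$$
E=E_n,\quad e=e_0,\quad T=T_n,\quad V=V_{n+1}(E,e),\quad \bar E=E/ke.
$$
Suppose that $k[V]^T$ is finitely generated.

### Step 1. A finitely generated section ring

Let $P\subset\mathrm{GL}_{n+1}$ be the stabiliser of the line $ke$. Then $T$ is normal in $P$, and $P/T\cong\mathbb G_m\times\mathrm{GL}_n$. Identify $E^{\oplus(n+1)}$ with the space of square matrices, on which $P$ acts by left multiplication. Consider the affine $P$-variety
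$$
Z=\mathrm{GL}_{n+1}\times Q(E,e)\times(\bar E^*)^{n-2}\times\bar E\times(ke\smallsetminus\{0\}).
$$
The first two factors form the open set $\det\neq0$ in $V$. The function $\det$ is $T$-invariant, and $T$ acts trivially on the other factors. So $k[Z]^T$ is finitely generated by (F1). By (F3),
$$
A:=k[Z]^P
$$
is finitely generated.

Let $\mathbb P^n$ be the space of lines in $E$, and let $\mathcal Q=(E\otimes\mathcal O)/\mathcal O(-1)$ be the universal quotient bundle. Let $S$ be the affine space $\operatorname{Sym}^4(E^*)\oplus(E^*)^{n-2}$, and put
$$
\mathcal C=\{(x;F,l_1,\dots,l_{n-2})\in\mathbb P^n\times S:\ F(x)=l_1(x)=\dots=l_{n-2}(x)=0\}.
$$
We also write $\mathcal Q$ and $\mathcal O(1)$ for their pullbacks to $\mathcal C$.

The map
$$
(g,F,(l_i),w,v)\longmapsto\bigl(g^{-1}(ke);\ F\circ g,\ (l_i\circ g);\ g^{-1}w,\ g^{-1}v\bigr)
$$
sends $Z$ to the fibre product over $\mathcal C$ of the total space of $\mathcal Q$ and the complement of the zero section in $\mathcal O(-1)$. It is the base change of the Zariski-locally trivial $P$-torsor $\mathrm{GL}_{n+1}\to\mathbb P^n$, $g\mapsto g^{-1}(ke)$. Therefore $A$ is the ring of functions on this fibre product:
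$$
A=\bigoplus_{a\ge0,\ b\in\mathbb Z}H^0\bigl(\mathcal C,\operatorname{Sym}^a(\mathcal Q^*)\otimes\mathcal O(b)\bigr).
$$

Let $Y=\operatorname{Proj}_{\mathcal C}\operatorname{Sym}(\mathcal Q^*)$. Let $\Lambda$ be the tautological quotient line bundle of $\mathcal Q^*$ on $Y$, and put $\mathcal L_{a,b}=\Lambda^a\otimes\mathcal O(b)$. Then $Y\to S$ is projective, and
$$
A=\bigoplus_{a\ge0,\ b\in\mathbb Z}H^0(Y,\mathcal L_{a,b}).
$$

### Step 2. An elliptic curve in one fibre

Choose an elliptic curve $\Gamma$ and line bundles $L_1,L_2$ of degree two such that $L_2\otimes L_1^{-1}$ is not torsion. This is possible because $k$ is uncountable. Put $L=L_1\otimes L_2$.

The bundle $L_1\oplus L_2$ is globally generated, and its space of sections has dimension four. The hyperplanes of sections that fail to generate it at a given point form a line in the dual $\mathbb P^3$. These lines sweep out at most a surface. Hence three general sections generate the bundle, and we obtain an exact sequence
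$$
0\to L^{-1}\to\mathcal O_\Gamma^3\to L_1\oplus L_2\to0 .
$$
It defines a morphism $\varphi$ from $\Gamma$ to the plane $\{x_3=\dots=x_n=0\}\subset\mathbb P^n$, with
$$
\varphi^*\mathcal O(1)=L,\qquad \varphi^*\mathcal Q=\mathcal F:=L_1\oplus L_2\oplus\mathcal O_\Gamma^{n-2}.
$$

Since $\deg L=4$, the morphism $\varphi$ is finite, and its image is a plane curve of degree dividing four. Let $F_0(x_0,x_1,x_2)$ be the power of its equation that has degree four. Put $s_0=(F_0,x_3,\dots,x_n)\in S$. Then $\Gamma\to\mathcal C_{s_0}$ is finite and surjective. So is its base change
$$
Y_\Gamma:=\operatorname{Proj}_\Gamma\operatorname{Sym}(\mathcal F^*)\longrightarrow Y_{s_0}.
$$

The quotient $\mathcal F^*\to L_1^{-1}$ gives a section of $Y_\Gamma\to\Gamma$, and hence a morphism $\iota:\Gamma\to Y_{s_0}\subset Y$. It satisfies
$$
\iota^*\mathcal L_{a,b}=L_1^{b-a}\otimes L_2^{b},\qquad \deg\iota^*\mathcal L_{a,b}=2(2b-a).
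$$
Let $B=\bigoplus B_{a,b}$ be the image of the homomorphism
$$
\iota^*:A\longrightarrow\bigoplus_{a\ge0,\ b\in\mathbb Z} H^0(\Gamma,\iota^*\mathcal L_{a,b}).
$$
It is a finitely generated bigraded algebra, and $B_{0,0}=k$.

### Step 3. The degrees occurring in $B$

**(i)** *If $B_{a,b}\ne0$ and $(a,b)\ne(0,0)$, then $2b-a>0$.*

If $2b-a<0$, then $\iota^*\mathcal L_{a,b}$ has negative degree. If $a=2b\ne0$, it is the nontrivial degree-zero bundle $(L_2\otimes L_1^{-1})^b$. In both cases it has no nonzero section.

**(ii)** *If $0<a<2b$, then $B_{Na,Nb}\neq0$ for some $N\ge1$.*

The bundle $\operatorname{Sym}^a(\mathcal F^*)\otimes L^b$ is a direct sum of line bundles of degree at least $4b-2a>0$, so it is ample. The relative Veronese embedding shows that the pullback of $\mathcal L_{a,b}$ to $Y_\Gamma$ is ample.

By (F6), $\mathcal L_{a,b}$ is ample on $Y_{s_0}$. Again by (F6), it is ample on the preimage of some principal open set $\{f\ne0\}\subset S$ containing $s_0$. On this preimage, some power $\mathcal L_{a,b}^N$ has a section that does not vanish at a chosen point of $\iota(\Gamma)$. After multiplication by a power of $f$, the section extends to $Y$. Since $f(s_0)\ne0$, its image in $B_{Na,Nb}$ is nonzero. This proves (ii).

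### Step 4. The contradiction

By (i), $B$ is generated over $k$ by finitely many bihomogeneous elements whose degrees $(a_i,b_i)$ satisfy $2b_i-a_i>0$. Choose $C$ with $a_i\le C(2b_i-a_i)$ for all $i$. Every nonzero $B_{a,b}$ contains a nonzero monomial in these generators. Hence
$$
B_{a,b}\ne0\quad\Longrightarrow\quad a\le C(2b-a).
$$
Apply (ii) to $(a,b)=(2m-1,m)$. We get $2m-1\le C$ for every $m\ge1$, which is impossible. ∎

## 4. From the unipotent radical to the group

In §§4–5, $k$ is algebraically closed, $U$ is the unipotent radical of $G$, and $R=G/U$.

Call a representation $\rho:U\to\mathrm{GL}(M)$ *$G$-stable* if, for every $g\in G(k)$, the representation $u\mapsto\rho(gug^{-1})$ is isomorphic to $\rho$.

**Lemma 4.1.** *A $G$-stable representation of $U$ is a direct summand of the restriction to $U$ of a representation of $G$.*

*Proof.* By (F5), choose a section $\sigma:R\to G$. Then $(r,u)\mapsto\sigma(r)u$ is an isomorphism of varieties $R\times U\to G$. Consider the following equations for $X\in\operatorname{End}(M)$:
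$$
X\rho(u)=\rho\bigl(\sigma(r)u\sigma(r)^{-1}\bigr)X\qquad\text{for all }u\in U. \tag{1}
$$
Expand both sides in a basis of $k[U]$. Only finitely many coefficients occur, so (1) is a finite homogeneous linear system over $k[R]$.

Choose $r_0\in R(k)$ at which this system has maximal rank. Choose a minor $\Delta$ of that size with $\Delta(r_0)\ne0$, taking $\Delta=1$ if the rank is zero. All larger minors vanish identically, since $R$ is reduced. By Cramer's rule, every solution at $r_0$ extends to a solution over $k[R][1/\Delta]$. Multiplying by a high power of $\Delta/\Delta(r_0)$ gives a solution over $k[R]$ with the same value at $r_0$.

By $G$-stability, there is an invertible solution at $r_0$. We therefore obtain a morphism $X:R\to\operatorname{End}(M)$ satisfying (1), with $X(r_0)$ invertible. Define $\Phi:G\to\operatorname{End}(M)$ by $\Phi(\sigma(r)u)=X(r)\rho(u)$. Equation (1) gives
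$$
\Phi(ugu')=\rho(u)\Phi(g)\rho(u')\qquad(u,u'\in U,\ g\in G). \tag{2}
$$
Moreover, $\Phi(g_0)$ is invertible for $g_0=\sigma(r_0)$.

Let $I$ be the space of morphisms $f:G\to M$ such that $f(ug)=\rho(u)f(g)$. It is a rational $G$-module under right translation. Define
$$
j:M\to I,\quad j(m)(g)=\Phi(g)m,\qquad\qquad \varepsilon:I\to M,\quad\varepsilon(f)=\Phi(g_0)^{-1}f(g_0).
$$
Then $\varepsilon j=\mathrm{id}$. By (2), $j$ is $U$-equivariant. So is $\varepsilon$, because
$$
\varepsilon(u\cdot f)=\Phi(g_0)^{-1}\rho(g_0ug_0^{-1})f(g_0)=\rho(u)\varepsilon(f).
$$
The $G$-submodule of $I$ generated by $j(M)$ is finite-dimensional, and it has $M$ as a $U$-direct summand. ∎

**Lemma 4.2.** *Let $V$ be a representation of $G$ such that $k[V]^U$ is not finitely generated. Embed $R$ in some $\mathrm{SL}_N$, and let $G$ act on $\mathrm{Mat}_N$ by left multiplication through $R$. Then $k[V\oplus\mathrm{Mat}_N]^G$ is not finitely generated.*

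*Proof.* Put $B=k[V]^U$ and $H=\mathrm{GL}_N$. Suppose that $k[V\oplus\mathrm{Mat}_N]^G$ is finitely generated. Inverting the invariant $\det$ shows that $D=(B\otimes k[H])^R$ is finitely generated.

By (F4), $H$ is an $R$-torsor over $\operatorname{Spec}k[H]^R$. Flat base change gives
$$
D\otimes_{k[H]^R}k[H]\ \cong\ (B\otimes k[R])^R\otimes k[H]\ \cong\ B\otimes k[H].
$$
So $B\otimes k[H]$ is finitely generated, and hence so is its quotient $B$. This is a contradiction. ∎

## 5. Stable counterexamples for the unipotent radical

This section proves the following statement.

**Proposition 5.1.** *If $\dim U\ge2$, there is a $G$-stable representation $M$ of $U$ such that $k[M]^U$ is not finitely generated.*

### 5.1. Two kinds of quotient

The group $G$ acts on $U$ by conjugation. We regard a representation $W$ of $G$ also as an additive algebraic group with a $G$-action.

**Lemma 5.2.** *If $\dim U\ge2$, there is a surjective $G$-equivariant homomorphism $U\to\bar U$ of one of the following kinds.*

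**(I)** *$\bar U=W$ is a representation of $G$ of dimension at least two.*

**(II)** *The characteristic is $p>0$, and $\bar U=k\times W$ as a variety, for a nonzero representation $W$ of $G$. The group law and the $G$-action are*
$$
(a,b)(a',b')=(a+a',\ b+b'+c(a,a')),\qquad g\cdot(a,b)=(\chi(g)a,\ gb+\gamma(g,a)),
$$
*where $c:k^2\to W$ and $\gamma:G\times k\to W$ are morphisms and $\chi(g)\in k^\times$.*

*Proof.* In characteristic zero, take $\bar U=U/[U,U]$. The exponential identifies it equivariantly with its Lie algebra. A nilpotent Lie algebra is generated by any lift of a basis of its abelianisation, so $\dim\bar U\ge2$.

Assume that the characteristic is $p>0$. We first show that every nontrivial smooth connected subgroup $N\subset U$ that is normal in $G$ maps equivariantly onto a simple representation of $G$.

The subspace $\operatorname{Hom}(N,\mathbb G_a)\subset k[N]$ is a nonzero rational $G$-module. Choose a simple submodule and write it as $W^*$. Evaluation gives a nonzero equivariant homomorphism $N\to W$. Its image is a smooth connected $G$-stable subgroup of positive dimension. The tangent space of the image at $0$ is a nonzero submodule of $W$, hence equals $W$. So the homomorphism is surjective.

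Apply this to $N=U$. If the resulting representation has dimension at least two, we are in case (I). Otherwise let $U_1$ be the reduced identity component of the kernel. It is normal in $G$ and has dimension $\dim U-1\ge1$. Apply the same observation to $U_1$, obtaining a surjection $U_1\to W$ with $W$ simple.

Let $K$ be the scheme-theoretic kernel of $U_1\to W$. It is normal in $G$. Put $\bar U=U/K$. This is a smooth connected unipotent group containing $U_1/K\cong W$. The subspace $W^U$ is nonzero and $G$-stable, so it equals $W$. Thus $W$ is central in $\bar U$.

The quotient $\bar U/W=U/U_1$ is smooth, connected, unipotent and one-dimensional, so it is $\mathbb G_a$. By (F5), $\bar U\to\mathbb G_a$ has a section, which we may take to send $0$ to the identity. This gives the stated coordinates and group law. The action has the stated form because automorphisms of $\mathbb G_a$ are scalars. ∎

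We shall use the following observation in both cases.

**Lemma 5.3.** *Let $E\subset k[\bar U]$ be a finite-dimensional subspace containing $1$. Suppose that it is stable under $G$ and under the right translations $(\rho(u)f)(z)=f(zu)$. Then $V_r(E,1)$ is a $G$-stable representation of $U$.*

*Proof.* For $g\in G(k)$ put $(\kappa_gf)(z)=f(g^{-1}\cdot z)$. This is an automorphism of the pointed space $(E,1)$, and $\kappa_g\rho(u)\kappa_g^{-1}=\rho(g\cdot u)$. It therefore induces the required isomorphism on $V_r(E,1)$. ∎

### 5.2. Proof of Proposition 5.1 in case (I)

Let $n=\dim W$, and let $E=k\oplus W^*$ be the space of affine-linear functions on $W$. Choose coordinates on $W$. They identify $(E,1)$ with $(E_n,e_0)$, and the image of $U$ in $\mathrm{GL}(E)$ with $T_n$.

The representation $M=V_{n+1}(E,1)$ is $G$-stable by Lemma 5.3. Its invariants are not finitely generated by Theorem B. ∎

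### 5.3. Proof of Proposition 5.1 in case (II)

We adjoin a copy of $\mathrm{SL}_2$, over which the cocycle $c$ becomes trivial. After a change of coordinates, the orbits of $\bar U$ become the orbits of a vector group, and Theorem B applies.

Put $H=\mathrm{SL}_2$. For $a\in k$ and $h\in H$ write
$$
h=\begin{pmatrix}s&t\\x&y\end{pmatrix},\qquad a*h=\begin{pmatrix}1&a\\0&1\end{pmatrix}h=\begin{pmatrix}s+ax&t+ay\\x&y\end{pmatrix}.
$$
For $u=(a,b)\in\bar U$ put $u*h=a*h$. This action factors through the commutative group $\mathbb G_a$.

**Step 1. Trivialising the cocycle.** We claim that there is a morphism $\psi:H\times k\to W$ such that
$$
\psi(h,a+a')+c(a,a')=\psi(h,a)+\psi(a*h,a'). \tag{3}
$$

Associativity in $\bar U$ says that
$$
c(a_1,a_2)+c(a_1+a_2,a_3)=c(a_2,a_3)+c(a_1,a_2+a_3). \tag{4}
$$
The invariant open sets $H_x=\{x\ne0\}$ and $H_y=\{y\ne0\}$ cover $H$. On them put $\xi=s/x$ and $\eta=t/y$ respectively. Both functions increase by $a$ under $h\mapsto a*h$. By (4), the function $c(\xi,a)$ solves (3) on $H_x$, and $c(\eta,a)$ solves (3) on $H_y$.

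For a $W$-valued function $f$, put $\partial f(h,a)=f(a*h)-f(h)$. Adding $\partial f$ to a solution of (3) gives another solution. On $H_x\cap H_y$ take $f=c(\eta-\xi,\xi)$. The function $\eta-\xi$ is invariant, so (4) applied to $(\eta-\xi,\xi,a)$ gives
$$
c(\eta,a)-c(\xi,a)=\partial f.
$$
Since $H$ is affine, we can write $f=f_x-f_y$, with $f_x$ regular on $H_x$ and $f_y$ regular on $H_y$. The solutions $c(\xi,a)+\partial f_x$ and $c(\eta,a)+\partial f_y$ then agree on the overlap. They glue to the required $\psi$.

Define $\beta:H\times\bar U\to W$ by $\beta(h,(a,b))=b+\psi(h,a)$. Equation (3) becomes
$$
\beta(h,uu')=\beta(h,u)+\beta(u*h,u'). \tag{5}
$$

**Step 2. The representation.** Choose coordinates $b_1,\dots,b_m$ on $W$, and put $n=m+1\ge2$. Subscripts on $\beta$ and $\psi$ denote the corresponding components.

Regard the three morphisms
$$
c(a,a'),\qquad\gamma(g,a),\qquad\psi((-a)*h,a)
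$$
as polynomials in $a$. Choose a power $q\ge p$ of $p$ that is at least their degrees. Put
$$
E=\langle 1,a,a^2,\dots,a^q,\ b_1,\dots,b_m\rangle\subset k[\bar U].
$$
By the choice of $q$, this space is stable under right translations and under $G$. Let
$$
V=V_{n+1}(E,1),\qquad M=\mathrm{Mat}_2\oplus V,
$$
where $(\alpha,w)\in\bar U$ acts on $\mathrm{Mat}_2$ by left multiplication by $\left(\begin{smallmatrix}1&-\alpha\\0&1\end{smallmatrix}\right)$.

The summand $V$ is $G$-stable by Lemma 5.3. The summand $\mathrm{Mat}_2$ is $G$-stable by means of left multiplication by $\operatorname{diag}(\chi(g),1)$. So $M$ is a $G$-stable representation of $U$.

Suppose that $k[M]^U=k[M]^{\bar U}$ is finitely generated. Invert the determinant on $\mathrm{Mat}_2$, and use the equivariant isomorphism $H\times\mathbb G_m\to\mathrm{GL}_2$ given by $(h,d)\mapsto h\operatorname{diag}(1,d)$. It follows that $k[H\times V]^{\bar U}[d^{\pm1}]$ is finitely generated. Hence
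$$
k[H\times V]^{\bar U}\ \text{ is finitely generated,} \tag{6}
$$
where the action is $u\cdot(h,v)=(u^{-1}*h,\rho(u)v)$.

**Step 3. A basis of $E$ depending on $h$.** For $h\in H$ define the following functions of $z=(a,b)\in\bar U$:
$$
\begin{aligned}
&\epsilon_0=1,\qquad \epsilon_1=a^q,\\
&\epsilon_{1+i}(h)=\beta_i(z^{-1}*h,z)=b_i+\psi_i((-a)*h,a) &&(1\le i\le m),\\
&\phi_j(h)=(s-ax)^j(t-ay)^{q-j} &&(1\le j\le q-1).
\end{aligned}
$$
They lie in $E$ and depend regularly on $h$.

For every $h$ they form a basis of $E$. Indeed, $s-ax$ and $t-ay$ form a basis of the polynomials in $a$ of degree at most one. So the products $(s-ax)^j(t-ay)^{q-j}$, for $0\le j\le q$, form a basis of the polynomials of degree at most $q$. Since $q$ is a power of $p$, the two extreme products are $s^q-a^qx^q$ and $t^q-a^qy^q$, and these span $\langle1,a^q\rangle$. Finally, $\epsilon_{1+i}(h)$ equals $b_i$ modulo polynomials in $a$ of degree at most $q$.

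For $u=(\alpha,w)\in\bar U$ we have $\rho(u)\epsilon_0=\epsilon_0$ and
$$
\begin{aligned}
\rho(u)\,\epsilon_1&=\epsilon_1+\alpha^q\epsilon_0,\\
\rho(u)\,\epsilon_{1+i}(u*h)&=\epsilon_{1+i}(h)+\beta_i(h,u)\,\epsilon_0,\\
\rho(u)\,\phi_j(u*h)&=\phi_j(h).
\end{aligned} \tag{7}
$$
The first and third identities follow by substitution. For the second, note that $(zu)^{-1}*(u*h)=z^{-1}*h$. So the value of the left side at $z$ is $\beta_i(z^{-1}*h,zu)$. By (5), this equals $\beta_i(z^{-1}*h,z)+\beta_i(h,u)$.

Put $E'=E_n\oplus k^{q-1}$, with $T_n$ acting trivially on the second summand. Let $\Theta(h):E'\to E$ send the standard basis to the basis just constructed. It is an isomorphism of pointed spaces $(E',e_0)\to(E,1)$. Equations (7) say that
$$
\rho(u)\,\Theta(u*h)=\Theta(h)\,\tau\bigl(\alpha^q,\beta(h,u)\bigr). \tag{8}
$$

**Step 4. Comparing orbits.** Put $V'=V_{n+1}(E',e_0)$. The map $(h,v')\mapsto(h,\Theta(h)v')$ is an isomorphism of varieties $H\times V'\to H\times V$. Apply (8) with $u^{-1}*h$ in place of $h$. It shows that in the new coordinates $u=(\alpha,w)$ acts by
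$$
(h,v')\longmapsto\Bigl((-\alpha)*h,\ \ \tau\bigl(\alpha^q,\ w+\psi((-\alpha)*h,\alpha)\bigr)v'\Bigr).
$$
For fixed $h$ and $\alpha$, the vector $w+\psi((-\alpha)*h,\alpha)$ runs through all of $W$ as $w$ does. Therefore the orbits of $\bar U$ on $H\times V'$ are exactly the orbits of the *vector group* $T'=k\oplus W$ acting by
$$
(\alpha,w)\cdot(h,v')=\bigl((-\alpha)*h,\ \tau(\alpha^q,w)v'\bigr).
$$
A regular function is invariant if and only if it is constant on orbits. By (6), the algebra $k[H\times V']^{T'}$ is thus finitely generated.

The action of $T'$ commutes with the action of $\mathrm{SL}_2$ by right multiplication on the factor $H$. By (F3), the algebra
$$
\bigl(k[H\times V']^{T'}\bigr)^{\mathrm{SL}_2}=k[V']^{T'}=k[V']^{T_n}
$$
is finitely generated. The last equality holds because $\alpha\mapsto\alpha^q$ is surjective on $k$.

The inclusion $E_n\to E'$ and the projection $E'\to E_n$ are $T_n$-equivariant and preserve $e_0$. They exhibit $V_{n+1}(E_n,e_0)$ as a $T_n$-direct summand of $V'$. By (F2), this contradicts Theorem B. Hence $k[M]^U$ is not finitely generated. ∎

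## 6. Proof of Theorem A

### The case $u(G)\le1$

This direction is known; we recall the proof. By (F1), assume that $k$ is algebraically closed. By (F3), it suffices to show that $k[V]^U$ is finitely generated when $U\cong\mathbb G_a$.

We use Bunnett's argument [B]. Identify $U$ with the upper unitriangular subgroup of $\mathrm{SL}_2$. Then $\mathrm{SL}_2\times^UV$ is a vector bundle over $\mathrm{SL}_2/U=\mathbb A^2\smallsetminus\{0\}$. It extends to a vector bundle over $\mathbb A^2$, because reflexive sheaves on a regular surface are locally free. The added fibre has codimension two, so the ring $k[\mathrm{SL}_2\times V]^U$ of functions on $\mathrm{SL}_2\times^UV$ is finitely generated. Its ring of $\mathrm{SL}_2$-invariants is $k[V]^U$, and (F3) applies.

### The case $u(G)\ge2$

*Algebraically closed fields.* Proposition 5.1 gives a $G$-stable representation $M$ of $U$ whose invariants are not finitely generated. By Lemma 4.1, $M$ is a $U$-direct summand of a representation $V$ of $G$. By (F2), $k[V]^U$ is not finitely generated. Lemma 4.2 now gives the required representation of $G$.

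*Perfect fields.* A counterexample for $G_{\bar k}$ is defined over a finite Galois extension $k'/k$. Call this representation $V'$. As a $k$-vector space, $V'$ is a representation $V$ of $G$, with coaction
$$
V'\to V'\otimes_{k'}k'[G]=V'\otimes_kk[G].
$$
The representation $V\otimes_kk'$ is the direct sum of the Galois conjugates of $V'$. In particular it has $V'$ as a direct summand. By (F1) and (F2), $k[V]^G$ is not finitely generated.

*Imperfect fields.* Let $p$ be the characteristic. By the previous case there is a counterexample over the perfect closure of $k$, and hence over $k^{1/p^r}$ for some $r$. The field isomorphism $k^{1/p^r}\to k$, $\lambda\mapsto\lambda^{p^r}$, carries $G_{k^{1/p^r}}$ to the Frobenius twist $G^{(p^r)}$. So $G^{(p^r)}$ has a representation $V$ over $k$ whose invariants are not finitely generated.

Since $G$ is smooth, the relative Frobenius homomorphism $G\to G^{(p^r)}$ is faithfully flat. Pulling $V$ back along it gives a representation of $G$ with the same invariants. ∎

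**Example.** Let $G=R\ltimes W$, where $R\subset\mathrm{SL}(W)$ is reductive and $n=\dim W\ge2$. Then $G$ acts on the space $E$ of affine-linear functions on $W$. By Theorem B, Lemma 4.2 and (F1), the representation
$$
E^{\oplus(n+1)}\oplus Q(E,1)\oplus W^{\oplus n}
$$
has a ring of invariants that is not finitely generated. Here translations act trivially on the last summand. For $\mathrm{SL}_2\ltimes\mathbb G_a^2$ this is a counterexample of dimension $27$ over every field.
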